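\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\U}{\operatorname{U}}
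\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ball}{\operatorname{ball}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Polynomial representations and Dixmier's problem\\ for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A topological group is unitarizable if all its uniformly bounded Hilbert space representations are similar to unitary ones. We prove that every unitary representation of finite type of such a group generates an injective von Neumann algebra. This extends the recent solution of Dixmier's problem for discrete groups to a theorem on all topological groups. The proof takes place on high tensor powers, where mean values of operators almost commute. It also solves Dixmier's problem for the unitary group of an arbitrary von Neumann algebra $\cM$: this group is unitarizable if and only if $\cM$ is injective. A $C^*$-algebra $\cA$ is shown to be nuclear exactly when all smooth uniformly bounded representations of the Banach--Lie group $\U(\cA)_0$ are unitarizable. For unital $\cA$, this holds exactly when all bounded holomorphic representations of its unit ball are similar to $*$-representations. For stable and for properly infinite algebras we remove the smoothness assumption. As a consequence, the unitary groups of the Cuntz algebras are unitarizable without being amenable.
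\\
\textit{Mathematics Subject Classification 2020:} 22E66, 22A25, 43A07, 46L05, 46L10
\\
\textit{Keywords and phrases:} uniformly bounded representation, unitary group, polynomial representation, injective von Neumann algebra, nuclear $C^*$-algebra
\end{abstract}

\section{Introduction}\label{sec:1}

A {\it representation} of a topological group $G$ on a complex Hilbert space $\cH$ is a homomorphism $\pi\colon G\to\GL(\cH)$ with continuous orbit maps. It is {\it uniformly bounded} if
\[ |\pi|:=\sup_{g\in G}\|\pi(g)\|<\infty, \]
and {\it unitarizable} if it is similar to a unitary representation. The group $G$ is called {\it unitarizable} if all its uniformly bounded representations are. Day and Dixmier showed that amenable groups have this property, and Dixmier asked about the converse \cite{Da50,Di50}. For discrete groups the converse was recently proved in \cite{OA26a}. Here we are concerned with general topological groups, and above all with unitary groups of operator algebras.

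Belti\c t\u a and Neeb study the unitary group $\U(\cA)$ of a $C^*$-algebra through the multiplicative semigroup $\ball(\cA)$ of elements of norm less than one \cite{BN15,BN16}. Let $e^\cA$ be the $c_0$-direct sum of the symmetric powers $S^k(\cA)$, formed with the maximal $C^*$-norm. They show that every bounded holomorphic $*$-representation of $\ball(\cA)$ is the composition of
\[ \Gamma\colon\ball(\cA)\to e^\cA,\qquad \Gamma(b)=\sum_{k\ge0}b^{\otimes k}, \]
with a linear representation of $e^\cA$. Its homogeneous components are the {\it polynomial representations} of $\cA$. This theory presupposes compatibility with the involution. For linear representations nothing is lost by that assumption, since Kadison's similarity conjecture is now a theorem \cite{OA26b}. We shall see that in the nonlinear theory nothing is lost precisely when $\cA$ is nuclear.

Our main results are the following.
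\begin{itemize}
\item If a topological group $G$ is unitarizable and $\sigma$ is a unitary representation for which $\sigma(G)''$ is finite, then $\sigma(G)''$ is injective (Theorem~\ref{finite}).
\item The unitary group of a von Neumann algebra $\cM$, with the strong topology, is unitarizable if and only if $\cM$ is injective, that is, if and only if this group is amenable (Theorem~\ref{main-vN}).
\item A $C^*$-algebra $\cA$ is nuclear if and only if every smooth uniformly bounded representation of the Banach--Lie group $\U(\cA)_0$ is unitarizable. For unital $\cA$, another equivalent condition is that every bounded holomorphic representation of $\ball(\cA)$ be similar to a $*$-representation (Theorem~\ref{main-C}).
\item If $\cA$ is stable, or unital and properly infinite, then all uniformly bounded representations of $\U(\cA)_0$ have an automatic continuity property (Theorem~\ref{auto}), and smoothness can be omitted in the preceding statement.
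\end{itemize}
No separability is assumed. The last result shows that Dixmier's question has a negative answer for Banach--Lie groups, with $\U(\cO_2)$ as a counterexample. We do not know whether smoothness can be omitted for every nuclear $C^*$-algebra.

The closest earlier work is \cite{OA26a}, whose theorem is the case of the regular representation in our first result. Following Bo\.zejko--Fendler \cite{BF91} and Epstein--Monod \cite{EM09}, that paper splits a convolution operator into a part with sparse rows and a part with sparse columns. It then weights the entries with rank-one projections from a random frame, and compares a row with a column to bound the distance to the commutant. We borrow these ideas. Sparseness, however, is expressed there in the commutative algebra $\ell^\infty(G)$, and a general unitary representation comes with no such algebra. Our new step is to produce one asymptotically. On the $k$-th tensor power, the mean values of operators acting on a single factor commute up to errors of order $1/k$, a fact familiar from mean field theory \cite{RW89}. The resulting counterexamples are direct sums of polynomial representations of increasing degree.

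On the side of operator algebras, de la Harpe characterized injectivity by amenability of the unitary group \cite{dlH79} (see \cite{HS26} for arbitrary preduals). Pisier characterized nuclearity of $\cA$ by the simultaneous similarity of commuting homomorphisms of $\cA$ and of a second algebra, such as that of a free group \cite{Pi07}. In our problem no second algebra is available. A characterization of nuclearity through Ulam stability is the subject of \cite{Ul26}. Our automatic continuity theorem is related to the results of Kirillov, Olshanski and Pickrell on unitary representations of unitary groups of Hilbert spaces (see \cite{Ne14}). From these we take the idea of looking for a large corner that hardly moves a given vector.

We proceed as follows. Section~\ref{sec:2} collects the elementary examples that are used later. Section~\ref{sec:3} contains the estimates for mean values and a splitting lemma for non-injective algebras. These are combined in Section~\ref{sec:4} to construct non-unitarizable representations. Section~\ref{sec:5} treats the opposite direction, namely unitarization for nuclear algebras and automatic continuity. The characterizations of injectivity and nuclearity, with their applications, follow in Section~\ref{sec:6}.

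\medskip
{\bf Basic notation.} For a $C^*$-algebra $\cA$ with multiplier algebra $M(\cA)$ we write:
\begin{itemize}
\item $\cA_h$ for the hermitian part and $\ball(\cA)$ for the open unit ball;
\item $\U(\cA):=(\1+\cA)\cap\U(M(\cA))$ for the unitary group with the norm topology, and $\U(\cA)_0$ for its identity component;
\item $\U(\cM)_s$ for the unitary group of a von Neumann algebra $\cM$ with the $\sigma$-strong topology.
\end{itemize}
{\it Strong convergence} in $\cA$ means $\sigma$-strong convergence in $\cA^{**}$. For operators on a representation space we speak of {\it pointwise} convergence. A representation of $\U(\cA)_0$ is {\it smooth} if the vectors with smooth orbit maps are dense. An {\it invariant metric} for $\pi$ is a positive invertible operator $S$ with $\pi(g)^*S\pi(g)=S$ for all $g$; it exists if and only if $\pi$ is unitarizable. Scalar products are linear in the first variable. A {\it list} is a finite sequence, with repetitions allowed. We refer to \cite{Ta} for the general theory of von Neumann algebras, and recall that $\cA$ is nuclear if and only if $\cA^{**}$ is injective \cite{CE77}.

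\tableofcontents

\section{Some examples of uniformly bounded representations}\label{sec:2}

The examples in this section fix notation and reduce our problems to estimates for commutators.

\begin{ex}\label{ex-amen}
Let $\pi$ be a representation of $G$ with $c:=|\pi|<\infty$. The weakly closed convex hull of the operators $\pi(g)^*\pi(g)$ is compact, and $G$ acts on it continuously and affinely by $S\mapsto\pi(g)^*S\pi(g)$. If $G$ is amenable, there is a fixed point. This is an invariant metric $S$ with $c^{-2}\le S\le c^2$.
\end{ex}

\begin{ex}\label{ex-tri}
For a unitary representation $\sigma$ on $\cH$ and $a\in B(\cH)$, put
\begin{equation}\label{tri}
\sigma^a(g):=\begin{pmatrix}\sigma(g)&[\sigma(g),a]\\0&\sigma(g)\end{pmatrix}
=\begin{pmatrix}\1&-a\\0&\1\end{pmatrix}
\begin{pmatrix}\sigma(g)&0\\0&\sigma(g)\end{pmatrix}
\begin{pmatrix}\1&a\\0&\1\end{pmatrix}.
\end{equation}
Then $|\sigma^a|\le1+\sup_g\|[\sigma(g),a]\|$. Let $S=(S_{ij})$ be an invariant metric for $\sigma^a$. The first row of the invariance equation says that $S_{11}\in\sigma(G)'$ and $S_{11}[\sigma(g),a]=[\sigma(g),S_{12}]$. Hence $a-S_{11}^{-1}S_{12}\in\sigma(G)'$, and
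\[ \dist(a,\sigma(G)')\le\|S\|\,\|S^{-1}\|. \]

Now let $(\sigma_j,a_j)$ be a sequence of such pairs with
\begin{equation}\label{seq}
\sup_{j,g}\|[\sigma_j(g),a_j]\|\le\eps\quad\text{and}\quad\dist(a_j,\sigma_j(G)')\to\infty.
\end{equation}
Then $\pi:=\bigoplus_j\sigma_j^{a_j}$ is a representation with $|\pi|\le1+\eps$. It is not unitarizable, because an invariant metric for $\pi$ would compress to invariant metrics for all summands, with the same upper and lower bounds.
\end{ex}

Let $\cA$ be unital. By a {\it holomorphic representation} of $\ball(\cA)$ we mean a holomorphic multiplicative map $\Pi\colon\ball(\cA)\to B(\cH)$ for which $\Pi(\ball(\cA))\cH$ spans a dense subspace. It is similar to a $*$-representation if and only if there is a positive invertible $S$ with
\begin{equation}\label{star}
\Pi(b)^*S=S\,\Pi(b^*)\quad\text{for}\quad b\in\ball(\cA).
\end{equation}

\begin{ex}\label{ex-poly}
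Let $\sigma$ be a unital $*$-representation of $\cA$, and suppose that in Example~\ref{ex-tri} we have $G=\U(\cA)$ and $\sigma_j(g)=\sigma(g)^{\otimes k_j}\otimes\1$ with $k_1<k_2<\cdots$. Formula \eqref{tri} extends $\sigma_j^{a_j}$ to a multiplicative map on $\cA$ which is a homogeneous polynomial of degree $k_j$. For $b\in\ball(\cA)$, the M\"obius transformation
\[ z\mapsto(\1-bb^*)^{-1/2}(z\1+b)(\1+zb^*)^{-1}(\1-b^*b)^{1/2} \]
is holomorphic near the closed unit disk, is unitary for $|z|=1$, and takes the value $b$ at $0$. The maximum principle and homogeneity give $\|\sigma_j^{a_j}(b)\|\le(1+\eps)\|b\|^{k_j}$. Therefore $\Pi(b):=\bigoplus_j\sigma_j^{a_j}(b)$ is a holomorphic representation of $\ball(\cA)$, bounded by $1+\eps$.
\end{ex}

\begin{lem}\label{boundary}
Let $\Pi$ be a bounded holomorphic representation of $\ball(\cA)$. The pointwise limits $\pi(u):=\lim_{t\to1-}\Pi(tu)$ define a smooth uniformly bounded representation of $\U(\cA)$. Moreover, $\Pi$ is similar to a $*$-representation if and only if $\pi|_{\U(\cA)_0}$ is unitarizable.
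\end{lem}

\begin{proof}
Let $\Pi=\sum_k\Pi_k$ be the Taylor expansion at $0$ and $P_k:=\Pi_k(\1)$. Comparing coefficients in $\Pi(zb)=\Pi(z\1)\Pi(b)=\Pi(b)\Pi(z\1)$ gives $\Pi_k=P_k\Pi=\Pi P_k$ on the ball and $P_kP_l=\delta_{kl}P_k$. Thus each $\Pi_k$ is multiplicative, and $\cH_0:=\sum_kP_k\cH$ is dense. For $\xi\in\cH_0$, the limit $\pi(u)\xi$ exists and equals the finite sum $\sum_k\Pi_k(u)\xi$. This proves the first assertion.

A positive invertible $S$ is an invariant metric for $\pi|_{\U(\cA)_0}$ if and only if
\[ \la S\xi,\pi(u)\eta\ra=\la S\pi(u^*)\xi,\eta\ra\quad\text{for}\quad\xi,\eta\in\cH_0,\ u\in\U(\cA)_0. \]
Replacing $u$ by $zu$ with $|z|=1$, we see that this means $\Pi_k(u)^*S=S\Pi_k(u^*)$ for all $k$ and $u\in\U(\cA)_0$. Both sides are antiholomorphic in $u$. If they agree on $\exp(i\cA_h)$, they agree on $\exp(\cA)$ and hence on $\cA$. So the condition is equivalent to \eqref{star}.
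\end{proof}

\section{Mean values on tensor powers}\label{sec:3}

Let $\cK$ be a Hilbert space and $k\in\N$. The {\it mean value} of $b\in B(\cK)$ is
\[ \hat b:=\frac1k\sum_{j=1}^k\1^{\otimes(j-1)}\otimes b\otimes\1^{\otimes(k-j)}\in B(\cK^{\otimes k}). \]
The map $b\mapsto\hat b$ is unital and positive, and it transforms conjugation by a unitary $u$ into conjugation by $u^{\otimes k}$. Since operators on different factors commute,
\begin{equation}\label{comm}
\|[\hat b_1,\hat b_2]\|\le\frac2k\|b_1\|\,\|b_2\|.
\end{equation}
In this section we use \eqref{comm} to transfer an estimate for scalar coefficients to operator coefficients. We then show how non-injectivity supplies the operators to which it will be applied.

The scalar estimate is a variant of the frame lemma in \cite[Sect.~4]{OA26a}. We include the standard proof because we need a slightly better dimension.

\begin{lem}\label{frame}
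Let $L,d\in\N$, $n:=Ld$ and $r:=\lceil d\log(eL)\rceil$. There are rank-one projections $q_1,\dots,q_n\in M_r(\C)$ with
\[ \Big\|\sum_it_iq_i\Big\|\le100\quad\text{whenever}\quad t\in[0,1]^n,\ \sum_it_i\le d. \]
\end{lem}

\begin{proof}
Let $V$ be an $r\times n$ matrix with independent random entries $\pm r^{-1/2}$, and let $q_i$ be the projection onto its $i$-th column. For $J\subseteq\{1,\dots,n\}$ with $|J|=d$, let $V_J$ be the corresponding submatrix. For real unit vectors $y,z$, Hoeffding's inequality shows that $|\la V_Jz,y\ra|>5$ has probability at most $2e^{-25r/2}$. The two real unit spheres have $\frac14$-nets with at most $9^r$ and $9^d\le9^r$ points, and $\|V_J\|$ is at most twice the maximum of $|\la V_Jz,y\ra|$ over these nets. There are at most $(eL)^d\le e^r$ sets $J$. As $2e^r9^{2r}e^{-25r/2}<1$, some $V$ satisfies $\|\sum_{i\in J}q_i\|=\|V_J\|^2\le100$ for all $J$. Finally, every $t$ as in the statement is a convex combination of indicator functions of sets with at most $d$ elements.
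\end{proof}

From now on we fix the cutoff function $f(s):=\max(0,1-2|s|)$.

\begin{lem}\label{mean}
Let $q_1,\dots,q_n$ be as in Lemma~\ref{frame} and let $m\in B(\cK)$ be hermitian. For all sufficiently large $k$, the estimate
\[ \Big\|\sum_if(\hat m)\,\hat b_i^{\,2}\,f(\hat m)\otimes q_i\Big\|\le101 \]
holds for all positive contractions $b_1,\dots,b_n\in B(\cK)$ with $\sum_ib_i\le\frac d2+m$.
\end{lem}

\begin{proof}
Otherwise there are $k_j\to\infty$ and, for each $j$, a tuple violating the estimate. Consider the quotient $Q$ of $\prod_jB(\cK^{\otimes k_j})$ by the ideal of sequences tending to $0$ in norm. By \eqref{comm}, the classes of the $\hat b_i$ and of $\hat m$ generate a commutative unital $C^*$-subalgebra of $Q$. Let $t_i$ and $s$ be their values under a character. Then $0\le t_i\le1$ and $\sum_it_i\le\frac d2+s$. Either $f(s)=0$, or $s<\frac12$ and $\sum_it_i^2\le d$. In both cases $f(s)^2\|\sum_it_i^2q_i\|\le100$. So the class of our sum in $M_r(Q)$ has norm at most $100$. This norm is the limit superior of the norms along the sequence, a contradiction.
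\end{proof}

\begin{lem}\label{split}
Let $\cN\subseteq B(\cK)$ be a von Neumann algebra with a faithful normal tracial state $\tau$ and without non-zero injective direct summands. Let $\Lambda\subseteq\U(\cN)$ be a subgroup with $\Lambda''=\cN$, and let $L\in\N$. Then there are $d\in\N$, a list $x_1,\dots,x_n\in\Lambda$ of length $n=Ld$, positive contractions $p_i\in B(\cK)$, and $m,m'\in\cN_h\cap\ker\tau$ such that
\begin{equation}\label{eq-split}
\sum_ip_i\le\frac d2+m\quad\text{and}\quad\sum_ip_i'\le\frac d2+m',\qquad\text{where }p_i':=x_i^*(\1-p_i)x_i.
\end{equation}
\end{lem}

\begin{proof}
Put $\eps:=1/(4L)$. Let $\cS$ be the non-empty set of all states of $B(\cK)$ that extend $\tau$. It is invariant under the action $(x\cdot\psi)(b):=\psi(x^*bx)$ of $\Lambda$. In the standard form of $B(\cK)^{**}$, each state $\psi$ of $B(\cK)$ is implemented by a vector $\xi_\psi$ in the positive cone. The operators $U_x:=xJxJ$ form a unitary representation of $\Lambda$ with $U_x\xi_\psi=\xi_{x\cdot\psi}$. The inequality $\|\xi_\phi-\xi_\psi\|^2\le\|\phi-\psi\|$ of \cite{Ha75} reads
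\begin{equation}\label{PS}
1-\tfrac12\|\phi-\psi\|\le\la\xi_\phi,\xi_\psi\ra.
\end{equation}

{\bf Step 1:} We claim that there is a list $x_1,\dots,x_n\in\Lambda$ with
\begin{equation}\label{small}
\Big\|\sum_iU_{x_i}\xi_\psi\Big\|\le\eps n\quad\text{for all}\quad\psi\in\cS.
\end{equation}
Suppose not. For a non-empty finite symmetric set $F\subseteq\Lambda$, consider the positive contraction $R:=\frac12\big(\1+|F|^{-1}\sum_{x\in F}U_x\big)$. Each power $R^l$ is the average of $U$ over a list. So there is $\psi\in\cS$ for which $\zeta:=R^l\xi_\psi$ satisfies $\|\zeta\|>\eps$. We have
\[ \frac1{4|F|}\sum_{x\in F}\|U_x\zeta-\zeta\|^2=\la(\1-R)R^{2l}\xi_\psi,\xi_\psi\ra\le\frac1{2l+1}. \]
Moreover, $\|y\zeta\|\le\|y\|_2:=\tau(y^*y)^{1/2}$ for $y\in\cN$, since $\zeta$ is an average of vectors $\xi_\phi$ with $\phi\in\cS$. Let $F$ increase and take $l\ge|F|/\delta$ with $\delta\to0$. A weak-$*$ cluster point of the functionals $b\mapsto\la b\zeta,\zeta\ra$ is then a $\Lambda$-invariant positive functional $\theta$ on $B(\cK)$ with $\theta(\1)\ge\eps^2$ and $\theta|_\cN\le\tau$.

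Invariance gives $\theta(by)=\theta(yb)$ for $b\in B(\cK)$ and $y$ in the span of $\Lambda$. Both sides are bounded by $\|b\|\,\|y\|_2$, so the equality holds for all $y\in\cN$. In particular $\theta|_\cN$ is a non-zero normal trace; let $z$ be its central support. For $0\le b\le\1$ in $B(z\cK)$, the functional $y\mapsto\theta(by)$ on $\cN z$ is positive and dominated by $\theta$. It therefore equals $\theta(E(b)\,\cdot\,)$ for a unique $E(b)\in\cN z$. This defines a conditional expectation of $B(z\cK)$ onto $\cN z$ (the hypertrace argument of \cite{Co76}). Thus $\cN z$ is injective, contrary to the hypothesis, and the claim follows. Repeating the list $L$ times, we may assume that $n=Ld$.

{\bf Step 2:} For states $\phi,\psi$ of $B(\cK)$, positive contractions $p_i$, and $m,m'\in\cN_h\cap\ker\tau$, put
\[ \Phi:=\phi\Big(\sum_ip_i-m\Big)+\psi\Big(\sum_ip_i'-m'\Big). \]
For fixed $(\phi,\psi)$, the infimum of $\Phi$ is $-\infty$ unless $\phi,\psi\in\cS$. In that case, by \eqref{PS} and \eqref{small}, it equals
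\[ \sum_i\Big(1-\tfrac12\|\phi-x_i\cdot\psi\|\Big)\le\sum_i\la\xi_\phi,U_{x_i}\xi_\psi\ra\le\eps n. \]
The function $\Phi$ is affine and continuous on the weak-$*$ compact convex set of pairs $(\phi,\psi)$, and affine in the remaining variables. The minimax theorem \cite{Fa53} provides $p_i,m,m'$ with $\Phi\le2\eps n=d/2$ for all $\phi,\psi$. Taking $\psi\in\cS$ makes the second summand of $\Phi$ non-negative, and we obtain the first inequality in \eqref{eq-split}. Taking $\phi\in\cS$ gives the second.
\end{proof}

\section{Non-unitarizable representations of topological groups}\label{sec:4}

We first give a construction that works for any topological group. Its hypothesis is then verified for representations of finite type, and for unitary groups of von Neumann algebras of all types.

\subsection{The general construction}

\begin{defn}\label{system}
A unitary representation $\sigma$ of $G$ on $\cK$ {\it carries a tracial system} if there are $\cN\subseteq\sigma(G)'$, $\tau$ and $\Lambda$ as in Lemma~\ref{split} and, for every $k\in\N$, a state $\omega_k$ of $B(\cK^{\otimes k})$ such that
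\begin{enumerate}[\rm(T1)]
\item $\omega_k(y_1\otimes\cdots\otimes y_k)=\tau(y_1)\cdots\tau(y_k)$ for $y_1,\dots,y_k\in\cN$;
\item $\omega_k(Cx^{\otimes k})=\omega_k(x^{\otimes k}C)$ for $x\in\Lambda$ and $C\in\sigma^{\otimes k}(G)'$.
\end{enumerate}
\end{defn}

\begin{thm}\label{construction}
Suppose that $\sigma$ carries a tracial system, and let $\eps>0$. Then there are integers $k_1<k_2<\cdots$, finite multiples $\sigma_j$ of $\sigma^{\otimes k_j}$, and operators $a_j$ satisfying \eqref{seq}. In particular, $G$ has a non-unitarizable representation $\pi$ with $|\pi|\le1+\eps$.
\end{thm}

\begin{proof}
Fix $L\ge3$. Choose $d,n,x_i,p_i,m,m'$ by Lemma~\ref{split}, and then $r$ and $q_i$ by Lemma~\ref{frame}. Let $\epsilon_1,\dots,\epsilon_n$ be the coordinate functions on $\{\pm1\}^n$, viewed as diagonal matrices, and put
\[ w_i:=q_i\otimes\epsilon_i\in M_D(\C),\qquad D:=2^nr. \]
For the normalized trace on $M_D(\C)$ we have $\tr(w_iw_j)=\delta_{ij}/r$. For $k\in\N$ we write $X_i:=x_i^{\otimes k}$, $\chi:=f(\hat m)$ and $\chi':=f(\hat m')$. On $\cK^{\otimes k}\otimes\C^D$ we consider
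\[ \rho(g):=\sigma(g)^{\otimes k}\otimes\1\quad\text{and}\quad a:=\sum_i\chi\,\hat p_iX_i\,\chi'\otimes w_i. \]
We shall prove that, for all sufficiently large $k$,
\begin{equation}\label{two}
\sup_{g\in G}\|[\rho(g),a]\|\le203\quad\text{and}\quad
\dist(a,\rho(G)')\ge\frac14\Big(\frac L{2\log(eL)}\Big)^{1/2}.
\end{equation}
The theorem then follows by multiplying $a$ by $\eps/203$ and letting $L\to\infty$.

{\bf Step 1: the upper bound.} Fix $g\in G$, and put $b_i:=\sigma(g)p_i\sigma(g)^*$ and $b_i':=x_i^*(\1-b_i)x_i$. As $\sigma(g)$ commutes with $\cN$, the operators $b_i,b_i'$ also satisfy \eqref{eq-split}, and
\[ \rho(g)a\rho(g)^*-a=\sum_i\chi(\hat b_i-\hat p_i)X_i\chi'\otimes w_i. \]
We use the identities
\[ \hat b_i-\hat p_i=\hat b_i(\1-\hat p_i)-\hat p_i(\1-\hat b_i)+[\hat b_i,\hat p_i], \]
\[ (\1-\hat p_i)X_i=X_i\hat p_i',\qquad(\1-\hat b_i)X_i=X_i\hat b_i'. \]
They split the sum into three. The first is
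\[ \sum_i(\chi\hat b_i\otimes q_i\otimes\1)\,(X_i\otimes\1\otimes\epsilon_i)\,(\hat p_i'\chi'\otimes q_i\otimes\1). \]
The middle factors are unitary, so its norm is at most
\[ \Big\|\sum_i\chi\,\hat b_i^{\,2}\,\chi\otimes q_i\Big\|^{1/2}\,
\Big\|\sum_i\chi'(\hat p_i')^2\chi'\otimes q_i\Big\|^{1/2}. \]
By Lemma~\ref{mean} this is at most $101$ for all $k$ beyond a bound that does not depend on $g$. The second sum is estimated in the same way, with $b$ and $p$ exchanged. The third has norm at most $2n/k$ by \eqref{comm}. This proves the first inequality in \eqref{two}.

{\bf Step 2: the lower bound.} Put $\omega:=\omega_k$, $\tilde\omega:=\omega\otimes\tr$ and $Y:=\sum_iX_i^*\otimes w_i$. Then $\tilde\omega(Y^*Y)=\tilde\omega(YY^*)=n/r$. By (T2), $\tilde\omega([Y,C])=0$ for all $C\in\rho(G)'=\sigma^{\otimes k}(G)'\otimes M_D(\C)$. The Cauchy--Schwarz inequality thus gives
\begin{equation}\label{CS}
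|\tilde\omega([Y,a])|=|\tilde\omega([Y,a-C])|\le2\sqrt{n/r}\;\|a-C\|.
\end{equation}
On the other hand, $X_i^*\hat p_iX_i=\1-\hat p_i'$, and therefore
\begin{equation}\label{pairing}
r\,\tilde\omega([Y,a])=\sum_i\omega\big((X_i^*\chi X_i)(\1-\hat p_i')\chi'\big)-\sum_i\omega\big(\chi\,\hat p_i\,(X_i\chi'X_i^*)\big).
\end{equation}
Each of the cutoffs $\chi$, $\chi'$, $X_i^*\chi X_i$, $X_i\chi'X_i^*$ has the form $f(\hat y)$ for some $y\in\cN_h\cap\ker\tau$ independent of $k$. By (T1),
\[ \omega\big((\1-f(\hat y))^2\big)\le4\,\omega(\hat y^2)=\frac4k\,\tau(y^2). \]
Using Cauchy--Schwarz again, we see that omitting all cutoffs changes \eqref{pairing} by $O(k^{-1/2})$. Without cutoffs, its right hand side is
\[ n-\sum_i\omega(\hat p_i')-\sum_i\omega(\hat p_i)\ge n-d\ge\tfrac23n, \]
by \eqref{eq-split} and $\omega(\hat m)=\omega(\hat m')=0$. Hence $r|\tilde\omega([Y,a])|\ge n/2$ for large $k$, and \eqref{CS} yields $\|a-C\|\ge\frac14\sqrt{n/r}$. Since $r\le2d\log(eL)$, this is the second inequality in \eqref{two}.
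\end{proof}

\subsection{Representations of finite type}

\begin{thm}\label{finite}
Let $G$ be a topological group with a unitary representation $\sigma_0$ for which $\sigma_0(G)''$ is finite and not injective. Then some normal representation of $\sigma_0(G)''$ restricts to a representation of $G$ carrying a tracial system. In particular, $G$ is not unitarizable.
\end{thm}

\begin{proof}
Remove from $\sigma_0(G)''$ its largest injective direct summand, and cut the remainder down to the support of a normal tracial state. We obtain a direct summand $\cM$ with a faithful normal tracial state and without non-zero injective direct summands. Let $\cK:=L^2(\cM)$, with trace vector $\Omega$, and let $\sigma$ be the representation of $G$ by left multiplication.

Put $\cN:=\cM'$ and $\tau(x):=\la x\Omega,\Omega\ra$. The algebra $\cN$ is anti-isomorphic to $\cM$ and is generated by the group $\Lambda$ of right multiplications by the elements $\sigma(g)$. Let $\omega_k$ be the vector state of $\Omega_k:=\Omega^{\otimes k}$. Then (T1) holds. If $x$ is right multiplication by $y=\sigma(g)$, then $x\Omega=y\Omega$ and $x^*\Omega=y^*\Omega$. For every $C$ commuting with $y^{\otimes k}$ we obtain
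\begin{equation}\label{central}
\la Cx^{\otimes k}\Omega_k,\Omega_k\ra=\la C\Omega_k,(y^*)^{\otimes k}\Omega_k\ra=\la x^{\otimes k}C\Omega_k,\Omega_k\ra.
\end{equation}
This proves (T2), and Theorem~\ref{construction} applies.
\end{proof}

\subsection{The case of von Neumann algebras}

An algebra of type III has no trace, and we shall borrow one from its continuous core. An averaging argument then provides the states $\omega_k$.

\begin{prop}\label{vN}
Every non-injective von Neumann algebra $\cM$ has a normal unital representation $\sigma$ whose restriction to $G=\U(\cM)_s$ carries a tracial system.
\end{prop}

\begin{proof}
Either the finite or the properly infinite summand of $\cM$ is not injective. The first case is covered by Theorem~\ref{finite}, so we may assume that $\cM$ is properly infinite.

Let $\tilde\cM$ be the crossed product of $\cM$ by a modular group. It is semifinite, and it is generated by $\cM$ and a one-parameter unitary group $(\lambda_t)_{t\in\R}$ normalizing $\cM$. Averaging the dual action with an invariant mean gives a conditional expectation onto $\cM$, so $\tilde\cM$ is not injective. Choose a non-zero projection $q$ of finite trace which is orthogonal to the largest injective direct summand of $\tilde\cM$. A corner is injective only if the summand given by its central support is. Hence $q\tilde\cM q$ has no non-zero injective direct summand.

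Normalize the trace so that $\Omega:=q$ is a unit vector in $\cK:=L^2(\tilde\cM)q$. Let $\tilde\cM$ act on $\cK$ by left multiplication, and let $\sigma$ be the restriction to $\cM$. Let $\cN$ be the algebra of right multiplications by $q\tilde\cM q$, with $\tau(x):=\la x\Omega,\Omega\ra$ and $\Lambda:=\U(\cN)$. If $x\in\Lambda$ is right multiplication by $y$, then again $x\Omega=y\Omega$ and $x^*\Omega=y^*\Omega$. So \eqref{central} holds for all $C$ commuting with $\tilde\cM^{\otimes k}$.

Choose isometries $s_1,\dots,s_k\in\cM$ with orthogonal ranges and put $V:=s_1\otimes\cdots\otimes s_k$. For $u_1,\dots,u_k\in\U(\cM)$, the unitary
\[ u:=\sum_js_ju_js_j^*+\Big(\1-\sum_js_js_j^*\Big) \]
satisfies $u^{\otimes k}V=V(u_1\otimes\cdots\otimes u_k)$, and likewise for the adjoints. Therefore $V^*CV$ commutes with $\cM^{\otimes k}$ whenever $C\in\sigma^{\otimes k}(G)'$. For $t\in\R^k$ put $\lambda(t):=\lambda_{t_1}\otimes\cdots\otimes\lambda_{t_k}$. For $C\in B(\cK^{\otimes k})$, let $\Psi(C)$ be the weak average of $t\mapsto\lambda(t)V^*CV\lambda(t)^*$ with respect to an invariant mean on $\R^k$. The map $\Psi$ is unital and positive. It is a bimodule map over $\cN^{\otimes k}$, because this algebra commutes with $V$ and $\lambda(t)$. As the $\lambda(t)$ normalize $\cM^{\otimes k}$, it maps $\sigma^{\otimes k}(G)'$ into the commutant of $\tilde\cM^{\otimes k}$. Hence $\omega_k(C):=\la\Psi(C)\Omega_k,\Omega_k\ra$ satisfies (T1) and (T2).
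\end{proof}

\section{Unitarization for nuclear $C^*$-algebras}\label{sec:5}

For a nuclear algebra $\cA$ the group $\U(\cA)_0$ need not be amenable, so Example~\ref{ex-amen} does not apply directly. We shall average inside $\cA^{**}$ instead, which requires an additional continuity property. Throughout this section, $\pi$ is a representation of $\U(\cA)_0$ on $\cH$ with $c:=|\pi|<\infty$.

\subsection{Normal representations}

\begin{defn}
We call $\pi$ {\it normal} if $\pi(e^{ix_\alpha})\to\1$ pointwise for every bounded net $(x_\alpha)$ in $\cA_h$ that converges strongly to $0$.
\end{defn}

\begin{lem}\label{smooth}
If $\pi$ is smooth, then it is normal.
\end{lem}

\begin{proof}
For a smooth vector $\eta$, the derivative $Tx:=\frac{d}{dt}\big|_{t=0}\pi(e^{itx})\eta$ extends from $\cA_h$ to a bounded linear map $T\colon\cA\to\cH$. By the noncommutative little Grothendieck inequality \cite{Ha85}, there is a positive functional $\phi$ on $\cA$ with $\|Tx\|^2\le\phi(x^2)$ for $x\in\cA_h$. Hence $\|\pi(e^{ix})\eta-\eta\|\le c\,\phi(x^2)^{1/2}$. The assertion follows from the density of the smooth vectors.
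\end{proof}

\begin{prop}\label{unitarize}
If $\cA$ is nuclear and $\pi$ is normal, then $\pi$ has an invariant metric $S$ with $c^{-2}\le S\le c^2$.
\end{prop}

\begin{proof}
Put $\cM:=\cA^{**}$. For $0<t<2$, let
\[ W_t:=\{u\in\U(\cM)_s:\|u-\1\|\le t\}\quad\text{and}\quad W_t^\cA:=W_t\cap(\1+\cA)\subseteq\U(\cA)_0. \]
The map $x\mapsto e^{ix}$ is a homeomorphism of a closed ball of $\cM_h$, with the $\sigma$-strong topology, onto $W_t$. By Kaplansky's density theorem, $W_t^\cA$ is dense in $W_t$.

Let $(u_\alpha)$ be a net in $W_{1/2}^\cA$ converging to $u\in W_{1/2}$. Then $u_\beta^*u_\alpha\in W_1^\cA$ tends to $\1$, and normality gives
\[ \|\pi(u_\alpha)\xi-\pi(u_\beta)\xi\|\le c\,\|\pi(u_\beta^*u_\alpha)\xi-\xi\|\to0. \]
The same estimate applies to two different nets with limit $u$. So $\pi|_{W_{1/2}^\cA}$ extends to a pointwise continuous map $E\colon W_{1/2}\to B(\cH)$. Passing to limits, we see that $E(u)E(v)=E(uv)$ for $u,v\in W_{1/4}$, and that all finite products of values of $E$ have norm at most $c$.

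Let $\cF\subseteq\cM$ be a finite dimensional unital $*$-subalgebra. On $\U(\cF)\cap W_{1/4}$ the map $E$ is a local homomorphism. It therefore defines a representation, bounded by $c$, of the simply connected covering group of $\U(\cF)$. This group is the product of a compact group and a vector group, hence amenable. Every element of $\U(\cF)\cap W_{1/4}$ lies on a one-parameter arc in this set that starts at $\1$. Example~\ref{ex-amen} thus yields an operator $S_\cF$ with $c^{-2}\le S_\cF\le c^2$ and
\[ E(u)^*S_\cF E(u)=S_\cF\quad\text{for}\quad u\in\U(\cF)\cap W_{1/4}. \]

Since $\cM$ is injective, each of its finite subsets can be approximated $\sigma$-strongly$^*$ from a finite dimensional $*$-subalgebra \cite{Co76,El78}. Apply this to the logarithms of elements of $W_{1/4}$, truncate the hermitian parts of the approximants by continuous functional calculus, and exponentiate. We obtain a net $(\cF_\lambda)$ such that every $u\in W_{1/4}$ is the limit of elements $u_\lambda\in\U(\cF_\lambda)\cap W_{1/4}$. After passing to a subnet, $S_{\cF_\lambda}$ converges weakly to some $S$. As $E(u_\lambda)\xi\to E(u)\xi$ in norm, we get
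\[ \la SE(u)\xi,E(u)\xi\ra=\lim_\lambda\la S_{\cF_\lambda}E(u_\lambda)\xi,E(u_\lambda)\xi\ra=\la S\xi,\xi\ra. \]
This finishes the proof, because $W_{1/4}^\cA$ generates $\U(\cA)_0$.
\end{proof}

\subsection{The case of properly infinite algebras}

In this subsection $M(\cA)$ is properly infinite, that is, it contains a sequence of isometries with mutually orthogonal ranges. This includes all stable $C^*$-algebras.

\begin{thm}\label{auto}
If $M(\cA)$ is properly infinite, then every uniformly bounded representation of $\U(\cA)_0$ is normal.
\end{thm}

Three lemmas precede the proof. We fix $\xi\in\cH$ and put, for $x\in\cA_h$ and $\delta>0$,
\[ \mu(x):=\sup_{|t|\le1}\|\pi(e^{itx})\xi-\xi\|,\qquad
\nu(\delta):=\sup\{\|\pi(g)\xi-\xi\|:g\in\U(\cA)_0,\ \|g-\1\|\le\delta\}. \]
Continuity of $\pi$ means that $\nu(\delta)\to0$ as $\delta\to0$.

\begin{lem}\label{martingale}
Let $z_1,\dots,z_n\in\cA_h$ and $s:=n^{-1/2}$. Suppose that, for all $j$ and all choices of signs,
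\[ s\|z_j\|\le\delta\quad\text{and}\quad\|e^{\pm isz_j/2}\cdots e^{\pm isz_n/2}-\1\|\le\delta. \]
Then $\frac1n\sum_j\mu(z_j)\le5c^3\nu(\delta)$.
\end{lem}

\begin{proof}
Put $g_j:=e^{i\epsilon_jsz_j/2}$ with independent random signs $\epsilon_j$, and
\[ \eta_j:=\E\,\pi(g_{j+1}\cdots g_n)\xi,\qquad d_j:=\|\pi(e^{isz_j})\eta_j-\eta_j\|. \]
Then $\|\eta_j-\xi\|\le\nu(\delta)$. The vectors $\pi(g_1\cdots g_j)\eta_j$ form a martingale whose $j$-th difference is
\[ \frac{\epsilon_j}2\,\pi(g_1\cdots g_{j-1})\big(\pi(e^{isz_j/2})-\pi(e^{-isz_j/2})\big)\eta_j. \]
Its norm is at least $d_j/(2c^2)$. Martingale differences in a Hilbert space are orthogonal, so
\[ \sum_jd_j^2\le4c^4\,\E\|\pi(g_1\cdots g_n)\xi-\xi\|^2\le4c^4\nu(\delta)^2. \]
Write $t\in[-1,1]$ as $ls+t'$ with $l\in\mathbb Z$, $|l|\le\sqrt n$ and $|t'|\le s$. Telescoping gives $\|\pi(e^{ilsz_j})\eta_j-\eta_j\|\le c\sqrt n\,d_j$. Consequently $\mu(z_j)\le(2c+1)\nu(\delta)+c\sqrt n\,d_j$. We average over $j$ and use $\frac1n\sum_jd_j\le2c^2\nu(\delta)/\sqrt n$.
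\end{proof}

\begin{lem}\label{corner}
For every $\eps>0$ there is a projection $e\in M(\cA)$, equivalent to $\1$, such that $\mu(x)\le\eps$ for all hermitian contractions $x\in e\cA e$.
\end{lem}

\begin{proof}
Take orthogonal projections $e_1,\dots,e_n$ equivalent to $\1$. If each $e_j\cA e_j$ contains a hermitian contraction $z_j$ with $\mu(z_j)>\eps$, then Lemma~\ref{martingale} applies with $\delta=n^{-1/2}$. It gives $\eps<5c^3\nu(n^{-1/2})$, which is false for large $n$.
\end{proof}

\begin{lem}\label{rotation}
Let $e\in M(\cA)$ be a projection, $e^\perp:=\1-e$, and let $v_1,\dots,v_n\in M(\cA)$ be isometries with orthogonal range projections $e_j\le e$. Let $h_1,\dots,h_n\in\cA$ be contractions with $\|\frac1n\sum_jh_j^*h_j\|\le\kappa\le1$. Then the elements $z_j:=v_jh_je^\perp+(v_jh_je^\perp)^*$ satisfy
\[ \frac1n\sum_j\mu(z_j)\le5c^3\nu(2\sqrt\kappa). \]
\end{lem}

\begin{proof}
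We check the hypotheses of Lemma~\ref{martingale} for $\delta=2\sqrt\kappa$. Fix signs, and put $y_j:=\pm\frac s2v_jh_je^\perp$ and $\beta:=\frac12\sqrt\kappa$. Then
\[ \sum_j\|y_j\|^2\le\frac14\quad\text{and}\quad\Big\|\sum_jy_j^*y_j\Big\|\le\beta^2. \]
In particular, $s\|z_j\|=2\|y_j\|\le\delta$. Represent $M(\cA)$ faithfully on a Hilbert space. The unitary $R_j:=e^{i(y_j+y_j^*)}$ is the identity on the kernel of $e^\perp+e_j$. On the range of $e^\perp+e_j$ it is given by
\[ \begin{pmatrix}\cos|y_j|&iB_j^*\\iB_j&\cos|y_j^*|\end{pmatrix},\qquad\text{where }B_j^*B_j=\sin^2|y_j|\le y_j^*y_j. \]
Apply $R_n,R_{n-1},\dots,R_1$ successively to a unit vector $\zeta$. The component $e_j\zeta$ is changed only by $R_j$. Let $\alpha_j$ be the $e^\perp$-component just before $R_j$ is applied, and let $\alpha_0$ be its final value. Then $\alpha_n=e^\perp\zeta$ and
\[ \alpha_{j-1}-\alpha_j=(\cos|y_j|-\1)\alpha_j+iB_j^*e_j\zeta. \]
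Put $\Delta:=\max_j\|\alpha_j-\alpha_n\|$ and $\Theta:=\big(\sum_j\|y_j\alpha_j\|^2\big)^{1/2}$. The triangle inequality gives $\Theta\le\beta+\Delta/2$. We have $\|(\cos|y_j|-\1)\alpha_j\|\le\frac12\|y_j\|\,\|y_j\alpha_j\|$, and every partial sum of the $B_j^*e_j\zeta$ has norm at most $\beta$. Hence $\Delta\le\Theta/4+\beta$. Together these inequalities give $\Theta\le\frac{12}7\beta$ and $\Delta\le\frac{10}7\beta$.

The component $e_j\zeta$ changes by $iB_j\alpha_j+(\cos|y_j^*|-\1)e_j\zeta$. These changes are mutually orthogonal, and their sum has norm at most $\Theta+\beta^2/2$. Altogether
\[ \|R_1\cdots R_n\zeta-\zeta\|\le\Delta+\Theta+\beta^2/2\le4\beta=\delta. \]
The same argument applies to the shorter products $R_j\cdots R_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{auto}]
Suppose that normality fails for the vector $\xi$. We split the elements of an offending net into positive and negative parts, divide them by a fixed integer, and pass to a subnet. This gives $\eps>0$ and a net of positive contractions $x_\alpha\in\cA$, converging strongly to $0$, with
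\begin{equation}\label{bad}
\|\pi(e^{ix_\alpha})\xi-\xi\|\ge\eps\quad\text{for all }\alpha.
\end{equation}
This net converges weakly to $0$ in the Banach space $\cA$. By Mazur's theorem, for each $l\in\N$ some list of its members has an average of norm at most $1/l$.

Choose $e=e_{(l)}$ by Lemma~\ref{corner} with tolerance $1/l$. Apply Lemma~\ref{rotation}, with $\kappa=1/l$, to the square roots of the members of the list and also to $i$ times these square roots. We find a member $x=x_{(l)}$ of the net and an isometry $v$ with $vv^*\le e$ such that the elements
\[ y:=vx^{1/2}e^\perp,\qquad z:=y+y^*,\qquad z':=i(y-y^*) \]
satisfy $\mu(z)+\mu(z')\le10c^3\nu(2/\sqrt l)$. From now on we regard $x,e,y,z,z'$ as sequences indexed by $l$.

The sequences $(g_l)$ in $\U(\cA)_0$ with $\pi(g_l)\xi\to\xi$ form a group $K$, which is closed under uniform limits. Let $\mathfrak k$ be the set of bounded sequences $b$ in $\cA_h$ with $e^{itb}\in K$ for all $t\in\R$. The Trotter product and commutator formulas hold in the Banach algebra of bounded sequences. They show that $\mathfrak k$ is a real vector space closed under $(b,b')\mapsto i[b,b']$. By construction, $\mathfrak k$ contains $z$, $z'$ and every bounded hermitian sequence $b$ with $b=ebe$.

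Write $b:=ex^{1/2}v^*=b_1+ib_2$ with $b_1,b_2$ hermitian. Then $b=ebe$, and we have $by=exe^\perp$, $y^*y=e^\perp xe^\perp$ and $yy^*=eyy^*e$. Multiplying out gives
\[ exe^\perp+e^\perp xe=i[b_2,z]-i[b_1,z']\quad\text{and}\quad e^\perp xe^\perp=yy^*-\tfrac i2[z,z']. \]
As also $exe\in\mathfrak k$, we conclude that $x\in\mathfrak k$. This contradicts \eqref{bad}.
\end{proof}

\section{Dixmier's problem for unitary groups}\label{sec:6}

The results of the two preceding sections now combine into characterizations of injectivity and nuclearity.

\begin{thm}\label{main-vN}
For a von Neumann algebra $\cM$, the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $\cM$ is injective.
\item $\U(\cM)_s$ is amenable.
\item $\U(\cM)_s$ is unitarizable.
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence of (i) and (ii) is de la Harpe's theorem \cite{dlH79,HS26}, and (ii) implies (iii) by Example~\ref{ex-amen}. That (iii) implies (i) follows from Proposition~\ref{vN} and Theorem~\ref{construction}.
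\end{proof}

\begin{thm}\label{main-C}
For a $C^*$-algebra $\cA$, the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $\cA$ is nuclear.
\item Every smooth uniformly bounded representation of $\U(\cA)_0$ is unitarizable.
\end{enumerate}
If $\cA$ is unital, they are also equivalent to
\begin{enumerate}[\rm(iii)]
\item Every bounded holomorphic representation of $\ball(\cA)$ is similar to a $*$-representation.
\end{enumerate}
If $M(\cA)$ is properly infinite, they are also equivalent to
\begin{enumerate}[\rm(iv)]
\item The Banach--Lie group $\U(\cA)_0$ is unitarizable.
\end{enumerate}
If $\cA$ is not nuclear, then {\rm(ii)} fails for a representation with bound arbitrarily close to $1$ which is a direct sum of unitarizable polynomial representations.
\end{thm}

\begin{proof}
Lemma~\ref{smooth} and Proposition~\ref{unitarize} show that (i) implies (ii). For unital $\cA$, (ii) implies (iii) by Lemma~\ref{boundary}. If $M(\cA)$ is properly infinite, then (i) implies (iv) by Theorem~\ref{auto} and Proposition~\ref{unitarize}, and (iv) clearly implies (ii).

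Now let $\cA$ be non-nuclear, so that $\cM:=\cA^{**}$ is not injective. Proposition~\ref{vN} and Theorem~\ref{construction} give a non-unitarizable representation $\pi=\bigoplus_j\sigma_j^{a_j}$ of $\U(\cM)_s$ with $|\pi|\le1+\eps$. Its summands are unitarizable and polynomial, so its restriction to $\U(\cA)_0$ is smooth. By Kaplansky's density theorem, $\exp(i\cA_h)$ is dense in $\exp(i\cM_h)=\U(\cM)_s$. An invariant metric for the restriction would therefore be invariant under $\U(\cM)$. Thus (ii) fails. If $\cA$ is unital, Example~\ref{ex-poly} provides a bounded holomorphic representation of $\ball(\cA)$ with boundary values $\pi|_{\U(\cA)}$. By Lemma~\ref{boundary}, it violates (iii).
\end{proof}

We can now say when the linearization theorem of Belti\c t\u a and Neeb holds without reference to the involution.

\begin{cor}\label{linear}
A unital $C^*$-algebra $\cA$ is nuclear if and only if every bounded holomorphic representation of $\ball(\cA)$ has the form $\Phi\circ\Gamma$ for a bounded algebra homomorphism $\Phi\colon e^\cA\to B(\cH)$.
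\end{cor}

\begin{proof}
By \cite{BN15}, bounded holomorphic $*$-representations have this form, and so do all representations similar to them. Conversely, by \cite{OA26b}, every bounded homomorphism of a $C^*$-algebra into $B(\cH)$ is similar to a $*$-homomorphism (adjoin a unit if necessary). So the condition is equivalent to Theorem~\ref{main-C}(iii).
\end{proof}

\begin{ex}\label{cuntz}
(a) The Cuntz algebra $\cO_n$, $n\ge2$, is nuclear and properly infinite, and its unitary group is connected \cite{Cu81}. Hence $\U(\cO_n)$ is unitarizable. It is not amenable, because a fixed point for its action on the state space would be a tracial state of $\cO_n$. We thus obtain a connected separable Banach--Lie group, with a faithful norm-continuous unitary representation, for which Dixmier's question has a negative answer.

(b) An arbitrary $C^*$-algebra $\cA$ is nuclear if and only if the Banach--Lie group $\U(\cA\otimes K(\ell^2))_0$ is unitarizable.

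(c) The algebra $B(\ell^2)$ is injective but not nuclear \cite{Wa76}. So the unitary group of $\ell^2$ is unitarizable in the strong topology, but not in the norm topology.
\end{ex}

\begin{ex}\label{full}
Theorem~\ref{finite} also applies to groups other than unitary groups. Let $\cR$ be an ergodic countable measure preserving equivalence relation on a non-atomic standard probability space. Its full group $[\cR]$, with the uniform topology, has a natural continuous unitary representation which generates the finite factor $L(\cR)$. This factor is injective if and only if $\cR$ is hyperfinite \cite{CFW81}, and in that case $[\cR]$ is amenable \cite{GP07}. Therefore $[\cR]$ is unitarizable if and only if it is amenable.
\end{ex}

\end{document}
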